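\documentclass[a4paper,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{final}[theorem]{Concluding remarks and questions}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{\textbf{On the Hodge Numbers of K-Equivalent Varieties}\\
\textbf{in Large Characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By a theorem of Kontsevich, K-equivalent complex projective
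manifolds have equal Hodge numbers. We prove the same over perfect fields of
characteristic $p$, in every dimension $n$, as soon as $p$ exceeds an explicit
bound depending on $n$ alone. The de Rham Betti numbers and the crystalline
cohomology groups, torsion included, agree as well. The smooth models needed
in the proof are constructed by means of weighted blow-ups.
\end{abstract}

\section{Introduction\label{INTRO}}

\noindent Batyrev \cite{BATYREV} showed by $p$-adic integration that birational
Calabi-Yau manifolds have equal Betti numbers, and Wang \cite{WANG} extended
this to \textit{K-equivalent} manifolds. Kontsevich introduced \textit{motivic
integration} in order to obtain the equality of the Hodge numbers; see
Denef-Loeser \cite{DL}.\medskip

\noindent Motivic integration is available in every characteristic
\cite{SEBAG}, \cite{CNS}. In characteristic $p$, however, Hodge numbers depend
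on $p$-torsion phenomena which neither point counts nor $\ell$-adic cohomology
detect, and the known way of extracting them from a motivic integral requires
smooth models of all the varieties occurring in it. In the present paper we
carry this out for $p$ large with respect to the dimension.\bigskip

\noindent\textsf{(a) }\textbf{K-equivalence. }Let $k$ be a perfect field of
characteristic $p>0$. A \textit{variety} is a geometrically integral, separated
$k$-scheme of finite type. Two smooth projective varieties $X,X'$ are
\textit{K-equivalent} if there are a normal projective variety $Y$ and
birational morphisms $Y\to X$, $Y\to X'$ with the same discrepancy divisor:
\begin{equation*}
K_{Y/X}=K_{Y/X'}.
\end{equation*}
This equality then holds on every normal model dominating $X$ and $X'$.

\begin{examples}\label{EXS}
(i) Birational smooth projective varieties with nef canonical divisors are
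K-equivalent, by the negativity lemma.\smallskip\newline
(ii) Any two projective crepant desingularizations of a normal projective
$\mathbb{Q}$-Gorenstein variety are K-equivalent.\smallskip\newline
(iii) Let $Z_1\neq Z_2$ be smooth prime divisors on a smooth hypersurface of a
smooth projective variety. Blowing them up in the two possible orders, one gets
two small resolutions of a variety with local equation $xy=gh$. Their
exceptional loci lie over $Z_1\cap Z_2$, which may have arbitrary hypersurface
singularities.
\end{examples}

\noindent\textsf{(b) }\textbf{Three polynomials. }For $X$ smooth and projective
set $h^{i,j}(X):=\dim_kH^j(X,\Omega_X^i)$ and
\begin{equation}\label{POLY}
\begin{array}{rcl}
E(X;u,v)&:=&\sum_{i,j}(-1)^{i+j}\,h^{i,j}(X)\,u^iv^j,\smallskip\\
P_{\mathrm{dR}}(X;t)&:=&\sum_s(-1)^s\dim_kH^s_{\mathrm{dR}}(X/k)\,t^s,\smallskip\\
P_{\mathrm{crys}}(X;t)&:=&\sum_s(-1)^s\,[H^s_{\mathrm{crys}}(X/W)]\,t^s.
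\end{array}
\end{equation}
Here $W$ is the ring of Witt vectors of $k$, and $[M]$ is the class of a
finitely generated $W$-module in the free abelian group on the indecomposable
modules $W$ and $W/p^a$. Thus $[M]$ determines $M$.

Annala, Satriano and Sundbo call a separated $k$-scheme of finite type
\textit{resolute} if its Borel-Moore motive is built in finitely many steps
from motives of smooth projective varieties. We need only the following
properties, which rest on Bondarko's weight structures and on \cite{AP}.

\begin{theorem}[{\cite[Thm.~A and \S3]{ASS}}]\label{RESOLUTE}
Smooth projective varieties are resolute. If $Z'\subset Z$ is closed and two of
$Z,Z',Z\smallsetminus Z'$ are resolute, then so is the third. The three
polynomials \emph{(\ref{POLY})} extend to invariants of resolute schemes which
are additive for such decompositions.
\end{theorem}

\noindent\textsf{(c) }\textbf{The problem. }The following question is treated
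in \cite{ASS}, where it is attributed to de Fernex and Mere.

\begin{problem}\label{PROBLEM}
Do K-equivalent smooth projective varieties in positive characteristic have the
same Hodge numbers\emph{?}
\end{problem}

\begin{remark}
(i) In \cite{ASS} the answer is shown to be affirmative \textit{under the
hypothesis} that all $k$-varieties admit projective resolutions. Without this
hypothesis it is proved there for birational Calabi-Yau varieties of dimension
at most $4$.\smallskip\newline
(ii) Resolutions exist for every $p$ in dimension at most $3$ \cite{CP}. In
higher dimensions, reduction of Hironaka's theorem modulo $p$ gives a bound on
$p$ which depends on the degrees of the equations, and therefore covers only
bounded families.\smallskip\newline
(iii) Resolution in large characteristic is the subject of a recent workshop
contribution by Perry and Schreieder \cite{PS}, which develops the projection
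method of Jung and Bogomolov-Pantev. We claim no priority for the existence of
smooth models in large characteristic. The statement which we need (Theorem
\ref{RES}) is proved below in full by a different method, and nothing from
\cite{PS} is used.
\end{remark}

\noindent\textsf{(d) }\textbf{Weighted blow-ups. }In characteristic $0$,
Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{MCQ} resolve
singularities by repeatedly blowing up a lexicographically optimal weighted
centre. (For plane curves in any characteristic see \cite{AQS}.) In
characteristic $p$ that centre does not improve the surface $z^p=yx^p$. We
minimize instead a linear form in the ordered weights, in the spirit of Kempf's
optimal one-parameter subgroups \cite{KEMPF}. Its coefficients decrease quickly
enough to make the minimizer unique, while their ratios are small enough,
compared with $p$, to control inseparability. This leads to the following answer
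to Problem \ref{PROBLEM}.

\begin{theorem}\label{MAIN}
Let $X,X'$ be K-equivalent smooth projective varieties of dimension $n$ over a
perfect field $k$ of characteristic
\begin{equation*}
\fbox{$\ p>2^{4^{N}},\qquad N=6n^2+3n+4.\ $}
\end{equation*}
Then, for all $i,j,s$,\smallskip\newline
\emph{(i)} \ \ $h^{i,j}(X)=h^{i,j}(X')$,\smallskip\newline
\emph{(ii)} \ $\dim_kH^s_{\mathrm{dR}}(X/k)=\dim_kH^s_{\mathrm{dR}}(X'/k)$,
\smallskip\newline
\emph{(iii)} $H^s_{\mathrm{crys}}(X/W)\cong H^s_{\mathrm{crys}}(X'/W)$ as
$W$-modules.
\end{theorem}

\noindent No assumption is made on the canonical divisor, on liftability, or on
the degrees of $X$, $X'$ and the birational map. The theorem says nothing about
the finitely many smaller primes.\medskip

\noindent All three assertions can be checked after an extension of perfect
fields. \textit{From now on $k$ is algebraically closed and uncountable.}

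\section{Comparing weightings\label{WEIGHTS}}

\noindent In \S\ref{WEIGHTS} and \S\ref{DESING} we fix any integer $N\geq4$,
assume that $p>2^{4^N}$, and use $n\leq N$ for the number of variables. Put
$\kappa:=16N^{2N+1}$, $c_{N+1}:=1$, and choose $\mathbb{Q}$-linearly independent
real numbers $c_N,\ldots,c_1$ with
\begin{equation}\label{CONST}
\kappa\,c_{j+1}^2\leq c_j\leq2\kappa\,c_{j+1}^2 .
\end{equation}
Since $2\kappa c_j\leq(2\kappa c_{j+1})^2$ and $2\kappa\leq2^{2^{N+1}}$, we have
\begin{equation}\label{PBIG}
4c_2\leq(2\kappa)^{2^{N-1}}\leq2^{4^N}<p .
\end{equation}
For $e\in\mathbb{R}_{\geq0}^n$ with decreasing rearrangement
$e_{(1)}\geq\cdots\geq e_{(n)}$ define
\begin{equation*}
\Phi(e):=\sum_{j=1}^nc_j\,e_{(j)}
=\max_{\pi\in\mathfrak{S}_n}\ \sum_{j=1}^nc_j\,e_{\pi(j)} .
\end{equation*}
This function is convex, non-decreasing in each variable, and unchanged when
zeros are appended to $e$.

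\begin{definition}
A \textit{weighting} of a power series ring in $n$ variables over a field is a
valuation of the form
\begin{equation*}
w\Big(\sum a_\alpha X^\alpha\Big)=\min\{\langle d,\alpha\rangle\mid a_\alpha\neq0\},
\end{equation*}
where $X_1,\ldots,X_n$ are formal coordinates and $d_1\geq\cdots\geq d_n\geq0$.
We call $d$ its \textit{type} and write $\Phi(w):=\Phi(d)$. The type is determined by
the images of the ideals $\{w\geq t\}$, $t>0$, in $\fm/\fm^2$.
\end{definition}

\begin{remark}\label{BASIC}
(i) Any coordinates $Y_j$ with $w(Y_j)\geq d_j$ define, with the weights $d_j$,
the same weighting. Indeed, the automorphism $X\mapsto Y$ maps each ideal
$\{w\geq t\}$ into itself, hence onto itself, the ring being Noetherian.
\smallskip\newline
(ii) For arbitrary coordinates $z$ the \textit{Hasse derivatives} are defined by
$f(z+T)=\sum(\partial^{[\alpha]}f)\,T^\alpha$. Giving each $T_j$ the weight
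$d_1$, we see that
\begin{equation}\label{CRUDE}
w(\partial^{[\alpha]}f)\geq w(f)-|\alpha|\,d_1 .
\end{equation}
\end{remark}

\noindent Let $R=k[\![x_1,\ldots,x_n]\!]$, let $\fp\subset R$ be a prime ideal,
and let $L\supset R/\fp$ be an algebraically closed field. Taylor expansion at
$\fp$,
\begin{equation*}
f\longmapsto\sum_\alpha(\partial^{[\alpha]}f\bmod\fp)\,y^\alpha,
\end{equation*}
makes $R$ a subring of $S:=L[\![y_1,\ldots,y_n]\!]$. Coordinates of $R$ become
coordinates of $S$ after subtraction of their constant terms, and the
corresponding Hasse derivatives of $S$ extend those of $R$.

\begin{proposition}[Dichotomy]\label{DICH}
Let $\mathcal{W}$ be a finite non-empty set of weightings of $S$, all of the same
type $d\in\mathbb{Q}^n$, and put $\nu(f):=\min_{w\in\mathcal{W}}w(f)$ for
$f\in R$. Then at least one of the following holds\emph{:}\smallskip\newline
\emph{(A)} There is a weighting $w_0$ of $R$ with $w_0\geq\nu$ and
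$\Phi(w_0)<\Phi(d)$.\smallskip\newline
\emph{(B)} There are coordinates $z_1,\ldots,z_n$ of $R$ such that every
$w\in\mathcal{W}$ restricts on $R$ to the weighting given by $z$ and $d$.
Moreover, $z_j\in\fp$ whenever $d_j>0$.
\end{proposition}

\noindent The proof occupies the rest of this section.\bigskip

\noindent\underline{$\bullet$ \textbf{Step 1: General linear coordinates.}}
Write $R_i:=k[\![x_i,\ldots,x_n]\!]$, with maximal ideal $\fm_i$, and
$S_i:=L[\![y_i,\ldots,y_n]\!]\supset R_i$. Set
\begin{equation*}
s_i:=\sup_{0\neq F\in\fm_i}\frac{\nu(F)}{\ord F},\qquad
\eta_i:=d_i-s_i,\qquad\eta:=\max_i\eta_i .
\end{equation*}
By successive $k$-linear changes of $x_i,\ldots,x_n$, for $i=1,\ldots,n$, we
arrange the following.\smallskip

\noindent$\triangleright$ Each $w\in\mathcal{W}$ is given by $d$ and by
coordinates $X_i\in y_i+S_{i+1}$, which depend on $w$. In particular, $w|_{S_i}$
is a weighting of type $(d_i,\ldots,d_n)$.\smallskip

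\noindent$\triangleright$ The supremum $s_i$ is approached by series $F$ which
contain the monomial $x_i^{\ord F}$.\smallskip

\noindent At the $i$-th stage fix a sequence of $F$'s approaching $s_i$. As $k$
is uncountable, we can choose the $x_i$-direction outside the zero sets of their
initial forms, and outside those of the linear parts of the coordinates $X_i$.
By Weierstrass preparation we may replace $X_i$ by a unit multiple lying in
$y_i+S_{i+1}$. We replace $X_l$, $l>i$, by its remainder in $S_{i+1}$ on division
by $X_i$. This does not change $w$, by \ref{BASIC} (i) and $d_i\geq d_l$.

Some Hasse derivative of $F$ of order $\ord F$ is a unit. Hence (\ref{CRUDE}),
applied in $S_i$, shows that $\eta_i\geq0$.

\begin{lemma}\label{DERIV}
Let $\delta\geq0$, and let $z_j\in x_j+\fm_{j+1}$, $i\leq j\leq n$, satisfy
$\nu(z_j)\geq d_j-\delta$. Then the Hasse derivatives w.r.t.\ $z_i,\ldots,z_n$
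satisfy
\begin{equation*}
w(\partial^{[\alpha]}f)\geq w(f)-\sum_{j\geq i}\alpha_j\big(d_j+(j-i)\delta\big)
\qquad(f\in S_i,\ w\in\mathcal{W}).
\end{equation*}
\end{lemma}

\noindent\textit{Proof.} We have $z_j=X_j+H_j(X_{j+1},\ldots,X_n)$ with
$w(H_j)\geq d_j-\delta$. The substitution $z\mapsto z+T$ sends $X_j$ to
$X_j+Y_j$, where
\begin{equation*}
Y_j=T_j-\big(H_j(X+Y)-H_j(X)\big).
\end{equation*}
Give $T_j$ the weight $d_j+(j-i)\delta$. By descending induction $Y_j$ has at
least this weight, because the expression in brackets has weight at least
$w(H_j)+(j-i+1)\delta$. Hence the substitution does not lower weights.
\hfill$\square$\bigskip

\noindent\underline{$\bullet$ \textbf{Step 2: Approximate coordinates.}}
Fix $\varepsilon>0$ and put
\begin{equation*}
\theta_i:=2\eta_i+\varepsilon,\qquad\delta:=N^{2N}(2\eta+\varepsilon).
\end{equation*}

\begin{lemma}\label{APPROX}
There are a power $q$ of $p$, coordinates $z_i\in x_i+\fm_{i+1}$ and series
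$b_i\in\fm_{i+1}$ such that no $z$-monomial of $b_i$ is a $q$-th power, and such
that, for $G_i:=z_i^q+b_i$,
\begin{equation*}
\nu(G_i)\geq q\,(d_i-\theta_i),\qquad\nu(z_i)\geq d_i-\delta\qquad(1\leq i\leq n).
\end{equation*}
\end{lemma}

\noindent\textit{Proof.} Take $F\in\fm_i$ as in Step 1, of order $r$, with
$\nu(F)/r>s_i-\varepsilon/2$. Multiplying by a unit, we may assume that $F$ is a
Weierstrass polynomial of degree $r$ in $x_i$. Write $2q-1=Mr+r'$, $0\leq r'<r$.
Then $F^Mx_i^{r'}$ is a Weierstrass polynomial of degree $2q-1$. By Lucas'
theorem, $\binom{j}{q-1}$ is $1$ in $k$ for $j\equiv-1\pmod q$, and $0$
otherwise. Therefore
\begin{equation*}
G_i:=\partial_{x_i}^{[q-1]}\big(F^Mx_i^{r'}\big)=x_i^q+a_i,\qquad a_i\in\fm_{i+1}.
\end{equation*}
By (\ref{CRUDE}), $\nu(G_i)\geq M\nu(F)-qd_i$. This is at least
$q(d_i-\theta_i)$ for all large $q$, and we choose one $q$ for all $i$.

We construct the $z_i$'s by descending induction. Suppose that
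$z_{i+1},\ldots,z_n$ are given, with $\nu(z_j)\geq d_j-\delta'$ and $\delta'\geq0$.
Consider the operator
\begin{equation*}
\Pi:=\sum_{0\leq\alpha_{i+1},\ldots,\alpha_n<q}(-z)^\alpha\,\partial^{[\alpha]}
\end{equation*}
on $S_{i+1}$. It fixes all $q$-th powers. On $R_{i+1}$ it kills the
$z$-monomials which are not $q$-th powers, again by Lucas' theorem. Put
\begin{equation*}
z_i:=x_i+(\Pi a_i)^{1/q},\qquad b_i:=a_i-\Pi a_i .
\end{equation*}
For $w\in\mathcal{W}$ we have
\begin{equation}\label{HDEF}
G_i=X_i^q+h,\qquad h:=(x_i-X_i)^q+a_i\in S_{i+1},\qquad w(h)\geq q(d_i-\theta_i),
\end{equation}
and $\Pi h=(z_i-X_i)^q$. Lemma \ref{DERIV}, applied in $S_{i+1}$, gives
$w(\Pi h)\geq w(h)-q\sum_{j>i}(j-i)\delta'$. Consequently,
\begin{equation*}
\nu(z_i)\geq d_i-\theta_i-\tfrac12N^2\delta' .
\end{equation*}
After at most $N$ steps the loss is at most
$(2\eta+\varepsilon)\sum_{l<N}(N^2/2)^l\leq\delta$.\hfill$\square$\bigskip

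\noindent\underline{$\bullet$ \textbf{Step 3: Dominating weights.}}
We say that a non-negative vector $e=(e_i,\ldots,e_n)$, not necessarily
decreasing, \textit{dominates on} $R_i$ if $\nu(f)\leq\langle e,\alpha\rangle$
whenever $z^\alpha$ occurs in $f\in R_i$. Put
\begin{equation*}
\sigma_i:=\theta_i+N\delta/p .
\end{equation*}

\begin{lemma}\label{DOM}
\emph{(i)} The vector with entries $\min(s_i,\,d_l+N\delta)$, $l\geq i$,
dominates on $R_i$.\smallskip\newline
\emph{(ii)} If $e$ dominates on $R_{i+1}$, then the vector with first entry $d_i$
and further entries $\min(d_i,\,e_l+\sigma_i)$, $l>i$, dominates on $R_i$.
\end{lemma}

\noindent\textit{Proof.} If $z^\alpha$ occurs in $f$ and $\alpha=\beta+\beta'$
with disjoint supports, then $z^{\beta'}$ occurs in $\partial^{[\beta]}f$. We use
this twice.\smallskip

\noindent(i) Let $\beta$ be the part of $\alpha$ supported on the indices with
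$d_l+N\delta<s_i$. Then $\nu(\partial^{[\beta]}f)\leq s_i|\beta'|$ by the
definition of $s_i$, and Lemma \ref{DERIV} gives the assertion.\smallskip

\noindent(ii) By the same splitting and (\ref{CRUDE}), a vector which dominates
on $R_i$ still does so after its entries are truncated at $d_i$. Also,
$(d_i,\ldots,d_i)$ dominates by (\ref{CRUDE}), which settles the case
$\sigma_i\geq d_i$. Assume $\sigma_i<d_i$ and put $\lambda:=1-\sigma_i/d_i$. Since
\begin{equation*}
\min(d_i,\,e_l/\lambda)\leq\min(d_i,\,e_l+\sigma_i),
\end{equation*}
it suffices to prove $w_1\geq\nu$ on $R_i$, where $w_1$ is the weighting which
gives $z_i$ the weight $d_i$ and $z_l$ the weight $e_l/\lambda$ for $l>i$.\smallskip

\noindent$\triangleright$ We first estimate $w_1(G_i)$. Let $z^\beta$ occur in
$b_i$. Some $\beta_l$ is not divisible by $q$. Let $\rho\leq q/p$ be the largest
power of $p$ dividing it. The series
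\begin{equation*}
z_l^{\rho}\,\partial_l^{[\rho]}G_i=z_l^{\rho}\,\partial_l^{[\rho]}b_i
\end{equation*}
lies in $R_{i+1}$ and contains $z^\beta$. By Lemma \ref{DERIV} its $\nu$-value is
at least $q(d_i-\theta_i)-\rho N\delta\geq q\lambda d_i$. As $e$ dominates, we get
$\langle e,\beta\rangle\geq q\lambda d_i$. Hence
\begin{equation}\label{W1G}
w_1(G_i)\geq q\,d_i .
\end{equation}

\noindent$\triangleright$ Now let $0\neq f\in R_i$. Since
$f^q\in R_{i+1}[\![z_i^q]\!]$, we can expand
\begin{equation*}
f^q=\sum_{j\geq0}f_j\,G_i^{\,j},\qquad f_j\in R_{i+1}.
\end{equation*}
For $w\in\mathcal{W}$ write also $f=\sum_mF_mX_i^m$, $F_m\in S_{i+1}$. The series
$h$ of (\ref{HDEF}) satisfies $w(h)\geq q\lambda d_i>0$, so it has no constant
term. Substituting $X_i^q=G_i-h$, we find
\begin{equation*}
f_j=\sum_{m\geq j}\binom{m}{j}F_m^{\,q}\,(-h)^{m-j}.
\end{equation*}
Here $w(F_m)\geq\max(0,\,w(f)-md_i)\geq\lambda(w(f)-md_i)$. It follows that
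$\nu(f_j)\geq q\lambda(\nu(f)-jd_i)$, and therefore
\begin{equation*}
w_1(f_j)\geq\nu(f_j)/\lambda\geq q\,(\nu(f)-jd_i).
\end{equation*}
Together with (\ref{W1G}) this gives $w_1(f^q)\geq q\,\nu(f)$.
\hfill$\square$\bigskip

\noindent\underline{$\bullet$ \textbf{Step 4: Proof of Proposition \ref{DICH}.}}
Assume that (A) fails. Fix $i$, start with the vector of Lemma \ref{DOM} (i), and
apply \ref{DOM} (ii) at the indices $i-1,\ldots,1$. We obtain a vector $e$ which
dominates on $R$. Its entries of index $\geq l$, and hence also $e_{(l)}$, are at
most
\begin{equation*}
\sum_{j<\min(l,i)}\sigma_j\ +\ \left\{
\begin{array}{ll}
d_l,&\text{if \ }l<i,\\
d_i-\eta_i,&\text{if \ }l=i,\\
d_l+N\delta,&\text{if \ }l>i.
\end{array}\right.
\end{equation*}
Since $\Phi(e)\geq\Phi(d)$ and $\sum_{l>j}c_l\leq2c_{j+1}$, we conclude that
\begin{equation*}
c_i\eta_i\leq2\sum_{j<i}c_{j+1}\sigma_j+2Nc_{i+1}\delta .
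\end{equation*}
Let $\varepsilon\to0$. With $\omega:=4N^{2N+1}\eta=\kappa\eta/4$, and using
(\ref{PBIG}), this becomes
\begin{equation}\label{RECUR}
c_i\eta_i\leq4\sum_{j<i}c_{j+1}\eta_j+\omega\Big(\frac{2c_2}{p}+c_{i+1}\Big)
\leq4\sum_{j<i}c_{j+1}\eta_j+\omega\Big(\frac12+c_{i+1}\Big).
\end{equation}
We claim that $c_i\eta_i\leq2\omega c_{i+1}$ for all $i$. If this holds for the
indices $j<i$, then by (\ref{CONST})
\begin{equation*}
4\sum_{j<i}c_{j+1}\eta_j\leq8\omega\sum_{j<i}\frac{c_{j+1}^2}{c_j}
\leq\frac{8N\omega}{\kappa}\leq\frac{\omega}{2},
\end{equation*}
and the claim for $i$ follows from (\ref{RECUR}) and $c_{i+1}\geq1$. Thus
$\eta_i\leq2\omega/\kappa=\eta/2$ for all $i$, which means that $\eta=0$.

Now $\delta=N^{2N}\varepsilon$. The values of $\nu$ lie in the discrete group
generated by the $d_j$'s, so for small $\varepsilon$ Lemma \ref{APPROX} yields
$\nu(z_j)\geq d_j$ for all $j$. Hence every $w|_R$ is at least the weighting given
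by $z$ and $d$. Conversely, if $z^\alpha$ occurs in $f$, then
$\partial^{[\alpha]}f$ is a unit, and Lemma \ref{DERIV} with $\delta=0$ gives
$w(f)\leq\langle d,\alpha\rangle$. Finally, $w(z_j)>0$ forces the constant term
$z_j\bmod\fp$ to vanish. This is (B).\hfill$\square$

\section{The desingularization procedure\label{DESING}}

\noindent$\blacktriangleright$ \textbf{The local invariant. }Let
$0\neq I\subset\fm$ be an ideal of $R$. A weighting is \textit{admissible} if
$w(I)\geq1$. We set
\begin{equation*}
\mu(I):=\inf\{\Phi(w)\mid w\text{ admissible}\},\qquad\mu(R):=\infty,
\end{equation*}
and call $w$ \textit{optimal} if it attains the infimum. Larger ideals have
larger (or equal) $\mu$.

The existence of an admissible weighting of type $d$ amounts to the solvability
in $R$ of a finite polynomial system $\Sigma(I,d)$. It expresses that unknowns
$X_1,\ldots,X_n$ generate $\fm$, and that the generators of $I$ are combinations
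of the finitely many minimal monomials $X^\alpha$ with
$\langle d,\alpha\rangle\geq1$. By the \textit{strong approximation theorem}
\cite{PP}, a finite polynomial system over a complete Noetherian local ring is
solvable as soon as it is solvable modulo every power of the maximal ideal.

\begin{lemma}\label{LOCAL}
\emph{(i)} There is exactly one optimal weighting, and its type is rational.
\smallskip\newline
\emph{(ii)} If $I$ is stable under a diagonal action of $\Gm$ on the coordinates
of $R$, then the optimal weighting can be given by homogeneous coordinates.
\smallskip\newline
\emph{(iii)} If $n<N$, the optimal weighting of $IR[\![t]\!]$ is that of $I$,
with weight $0$ for $t$.\smallskip\newline
\emph{(iv)} The values of $\mu$ contain no infinite strictly increasing sequence.
\end{lemma}

\noindent\textit{Proof.} (i) Take a minimizing sequence of admissible weightings
whose types converge, say to $d$. Fix $s$. For all late members of the sequence,
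each monomial with $|\alpha|<s$ and $\langle d,\alpha\rangle<1$ has weight $<1$,
so it occurs in no element of $I$. Hence $\Sigma(I,d)$ is solvable modulo
$\fm^s$ for all $s$, and the infimum is attained.

In the coordinates of an optimal weighting, the admissible decreasing weight
vectors form a rational polyhedron. The form $\sum c_je_j$ attains its minimum
there at a single vertex, because the $c_j$'s are $\mathbb{Q}$-independent. So
optimal weightings have rational type, and by the same independence they all have
the same type. Apply Proposition \ref{DICH} with $\fp=\fm$ to two of them. Since
(A) is impossible, they coincide.\smallskip

\noindent(ii) By uniqueness the ideals $\{w\geq t\}$ are $\Gm$-stable. Choose a
homogeneous basis of $\fm/\fm^2$ adapted to their images, lift it to homogeneous
elements of these ideals, and use \ref{BASIC} (i).\smallskip

\noindent(iii) Apply (ii) to the action which scales $t$. The coordinates of
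degree $0$ are coordinates of $R$ and define an admissible weighting of $I$. The
assertion follows from the monotonicity of $\Phi$ and from (i).\smallskip

\noindent(iv) Let $\mathfrak{a}_I$ be generated by the monomials occurring in $I$
in optimal coordinates, and view it as a monomial ideal in $N$ variables. Then
$\mu(I)$ is the minimum of $\Phi$ on the weight vectors which are $\geq1$ on
$\mathfrak{a}_I$. By Maclagan's theorem \cite{MACLAGAN} and the ascending chain
condition, every infinite sequence of monomial ideals has members
$\mathfrak{a}_i\supset\mathfrak{a}_j$ with $i<j$.\hfill$\square$\bigskip

\noindent$\blacktriangleright$ \textbf{The global centre. }Let $V$ be a smooth
variety of dimension $n\leq N$ and $0\neq I\subsetneq\mathcal{O}_V$ an ideal. For
closed points $x$ put $\mu_x(I):=\mu(I\widehat{\mathcal{O}}_{V,x})$. The
\textit{support} of a weighting is the zero locus of its coordinates of positive
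weight.

\begin{proposition}\label{CENTRE}
The sets $\{x\mid\mu_x(I)\leq a\}$ are closed. In particular, $\mu_x(I)$ attains
a minimum $\mu_{\min}$. The locus $Z$ of this minimum is smooth. There are unique
ideals $\mathcal{F}_t\subset\mathcal{O}_V$, $t\in\mathbb{R}$, trivial off $Z$,
whose completions at each $x\in Z$ are the ideals $\{w\geq t\}$ of the optimal
weighting. \'Etale locally along $Z$ they are given by one system of weighted
coordinates, with support $Z$.
\end{proposition}

\noindent\textit{Proof.} Let $Y\subset V$ be a closed subvariety such that $I$
has an admissible weighting of rational type $d$ at the geometric generic point
of $Y$. Apply Proposition \ref{DICH} to the formal branches $\fp$ of $Y$ at a
closed point $x\in Y$. We obtain:
\begin{equation}\label{SPEC}
\begin{array}{l}
\mu_x(I)\leq\Phi(d),\text{ and in case of equality the formal germ of $Y$ at $x$}\\
\text{lies in the support of the optimal weighting.}
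\end{array}
\end{equation}
Let $C_{d,s}\subset V$ be the set of scheme points at which $\Sigma(I,d)$ is
geometrically solvable modulo $\fm^s$. It is constructible, by Chevalley's
theorem. If all $d_j>0$, then for large $s$ it is exactly the set of points
having an admissible weighting of type $d$.

Truncating weights at $1$ and rounding them up preserves admissibility. So for
each $M\geq1$ the set $\{\mu_x\leq a\}$ is covered by finitely many such sets
$C_{d,s}$ with
\begin{equation*}
d_j\in\{\tfrac1M,\tfrac2M,\ldots,1\},\qquad\Phi(d)\leq a+\tfrac{2c_1}{M}.
\end{equation*}
By (\ref{SPEC}) its closure lies in $\{\mu_x\leq a+2c_1/M\}$. Hence it is closed.
As $V$ is Noetherian, the minimum is attained.

The optimal weightings at the points of $Z$ have a common type $d$. Let $x\in Z$.
By Artin approximation \cite{ARTIN}, $\Sigma(I,d)$ has a solution
$X_1,\ldots,X_n$ on an \'etale neighbourhood of $x$. At every nearby closed point
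of $Z':=\{X_j=0\text{ for }d_j>0\}$ it defines an admissible weighting with
$\Phi=\mu_{\min}$, which must be the optimal one. Thus $Z'\subset Z$. On the
other hand, the generic point of each component of $Z$ lies in all $C_{d,s}$. By
strong approximation (\ref{SPEC}) applies, and gives $Z\subset Z'$ near $x$. The
monomial ideals defined on these neighbourhoods have the same completions on
overlaps, by uniqueness, so they descend to $V$.\hfill$\square$\bigskip

\noindent$\blacktriangleright$ \textbf{One blow-up. }Let $\ell$ be a common
denominator of the $d_j$'s and $a_j:=\ell d_j$. We use W{\l}odarczyk's cobordant
presentation \cite{WLOD} of the weighted blow-up:
\begin{equation*}
B:=\operatorname{Spec}_V\bigoplus_{m\in\mathbb{Z}}\mathcal{F}_{m/\ell}\,t^{-m},
\qquad I':=t^{-\ell}I\,\mathcal{O}_B .
\end{equation*}
$B$ is a smooth $\Gm$-variety. \'Etale locally over $Z$ it has coordinates $t$ of
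degree $-1$ and $X'_j=t^{-a_j}X_j$ of degree $a_j$. Let $B_+$ be the complement
of the \textit{vertex locus} $\{X'_j=0\text{ for }a_j>0\}$. As in \cite{WLOD}, the
improvement is read off at the vertex.

\begin{proposition}\label{DROP}
If $n<N$, then $\mu_b(I')>\mu_{\min}$ for all closed points $b\in B_+$.
\end{proposition}

\noindent\textit{Proof.} The part $t\neq0$ of $B_+$ is
$(V\smallsetminus Z)\times\Gm$, and there Lemma \ref{LOCAL} (iii) applies.

Let $o$ be a point of the vertex locus with $t=0$, lying over $x\in Z$. Giving
$X'_j$ the weight $d_j$ and $t$ the weight $0$, we get an admissible weighting
$w'$ of $I'$ at $o$. We claim that it is optimal. By \ref{LOCAL} (ii) the optimal
weighting $w''$ at $o$ has homogeneous coordinates. The one of degree $-1$ is a
unit multiple of $t$, so we may take it to be $t$. Let $Y_j$, of degree $a_j$, be
the others, and let $e_j$ be their weights. The series
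$\overline{Y}_j(X):=Y_j(X,0)$ are homogeneous coordinates of
$\widehat{\mathcal{O}}_{V,x}=k[\![X]\!]$.

For $f\in I\widehat{\mathcal{O}}_{V,x}$, the reduction of $t^{-\ell}f$ modulo $t$
is the part of $f$ of $d$-weight $1$. Hence every monomial $\overline{Y}^\alpha$
of $f$ satisfies
\begin{equation*}
\text{either}\quad\langle d,\alpha\rangle=1\ \text{ and }\
\langle e,\alpha\rangle\geq1,\qquad\text{or}\quad
\langle d,\alpha\rangle\geq1+1/\ell .
\end{equation*}
For $\tau=1/(\ell+1)$ the weights $(1-\tau)d+\tau e$ on $\overline{Y}$ are thus
admissible for $I$. By convexity $\Phi(d)\leq(1-\tau)\Phi(d)+\tau\Phi(e)$. So
$\Phi(w'')\geq\Phi(e)\geq\Phi(d)$, which proves the claim.

The orbit of any $b\in B$ with $t=0$ has such a point $o$ in its closure. By
Proposition \ref{CENTRE}, applied to $B$, the minimum of $\mu_b(I')$ on $B$ is
therefore $\mu_{\min}$. Near $o$ it is attained only on the support of $w'$,
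which is the vertex locus. No orbit in $B_+$ meets this locus.
\hfill$\square$\bigskip

\noindent$\blacktriangleright$ \textbf{Iteration. }

\begin{theorem}\label{RES}
Let $P$ be a smooth projective variety of dimension $m$, where $3m+1\leq N$ and
$p>2^{4^N}$. Then every closed subvariety $Y\subset P$ admits a birational
morphism from a smooth projective variety.
\end{theorem}

\noindent\textit{Proof.} We may assume that $Y$ has codimension $r\geq1$. We
work with stacks $\mathcal{V}=[V/\mathbb{T}]$ of dimension $m$, where a torus
$\mathbb{T}$ acts faithfully and with finite stabilizers on a smooth variety $V$.
The first of them is $P$. As $\dim V$ will grow, we need charts of bounded
dimension.\smallskip

\noindent$\triangleright$ \textit{$\mathcal{V}$ is covered by smooth charts of
dimension $\leq2m$.} The stabilizer $H$ of $x\in V$ is diagonalizable. So it acts
faithfully on the tangent space at $x$, and hence on the $m$-dimensional normal
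space of the orbit. Its character group is therefore generated by $m$ elements.
Lift them to a homomorphism $\mathbb{T}\to\Gm^m$, and let $\mathbb{T}'$ be the
reduced identity component of the kernel. Then $\mathbb{T}'\cap H$ is trivial as
a group scheme. A small smooth transversal $U$ to the $\mathbb{T}'$-orbit of $x$
has dimension $\leq2m$, and $U\to\mathcal{V}$ is smooth.\smallskip

\noindent$\triangleright$ \textit{The centre descends.} The fibre product of
such a chart with a chart of dimension $\leq2m+1$ has dimension
$\leq3m+1\leq N$. Let $I$ be the ideal of an integral closed substack
$\mathcal{Y}\subset\mathcal{V}$ of codimension $r$. By \ref{LOCAL} (iii), $\mu$
is a well-defined function on the $k$-points of $\mathcal{V}$, computable on
any chart of dimension $\leq2m+1$, and the ideals $\mathcal{F}_t$ attached to its
minimum descend to $\mathcal{V}$. Form $B_+$ from their pull-backs to $V$. The
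weighted blow-up
\begin{equation*}
\mathcal{V}':=[B_+/(\mathbb{T}\times\Gm)]\longrightarrow\mathcal{V}
\end{equation*}
is again a stack of the above kind. It is proper over $\mathcal{V}$, is an
isomorphism off the centre, and induces a projective morphism of coarse spaces
(see \cite{QR}, \cite{WLOD}). The ideal of the strict transform of $\mathcal{Y}$
contains $I'$. By Proposition \ref{DROP}, applied on the charts, the minimum of
$\mu$ increases strictly.\smallskip

\noindent$\triangleright$ \textit{The process stops.} At a smooth point of
$\mathcal{Y}$ an admissible weighting has at least $r$ weights $\geq1$, so that
$\mu=c_1+\cdots+c_r$. By semicontinuity $\mu\leq c_1+\cdots+c_r$ on all of
$\mathcal{Y}$. If the minimum equals this number, then $\mathcal{Y}$ is the
centre, and hence smooth. Otherwise the centre misses the smooth locus of
$\mathcal{Y}$, and we blow it up. By \ref{LOCAL} (iv) this happens only finitely
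often.\smallskip

We arrive at a smooth stack $\mathcal{Y}$ with finite diagonalizable stabilizers,
whose coarse space is projective and birational over $Y$. By Bergh's
destackification theorem \cite[Thm.~1.2]{BERGH}, valid in any characteristic, a
sequence of blow-ups with smooth centres and of root stacks along smooth divisors
turns such a stack into one with smooth coarse space. This space is again
projective and birational over $Y$.\hfill$\square$

\section{Proof of the Theorem}

\noindent Let now $n=\dim X\geq1$, and put
\begin{equation*}
r:=(2n+1)\,n,\qquad N=3(r+1)+1=6n^2+3n+4 .
\end{equation*}
We write $Q$ for any one of the polynomials (\ref{POLY}), and $\mathbb{L}$ for
$uv$ or $t^2$, respectively. Degrees are total degrees. Since $Q$ will be
available only up to dimension $r$, we cannot apply it to an identity in the
completed Grothendieck ring. We truncate Kontsevich's argument at the jets of
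order $2n$.

\begin{lemma}\label{MEASURE}
Every separated $k$-scheme $Z$ of finite type and of dimension $\leq r$ is
resolute, and $\deg Q(Z)\leq2\dim Z$. If $\dim Z+e\leq r$, then
$Q(Z\times\mathbb{A}^e)=\mathbb{L}^e\,Q(Z)$.
\end{lemma}

\noindent\textit{Proof.} A variety of dimension $s\leq r$ is birational to a
hypersurface in $\mathbb{P}^{s+1}$. By Theorem \ref{RES} it has a dense open
subset in common with a smooth projective variety. Theorem \ref{RESOLUTE} and
induction on the dimension show that $Z$ is resolute. They also show that scissor
relations in dimension $\leq\dim Z$ express $Z$ as an integral combination of
smooth projective varieties $Z_i$ with $\dim Z_i\leq\dim Z$. This gives the degree
bound. Multiplying these relations by $\mathbb{A}^e$, we reduce the last assertion
to
\begin{equation*}
Q(Z_i\times\mathbb{P}^e)-Q(Z_i\times\mathbb{P}^{e-1})=\mathbb{L}^e\,Q(Z_i),
\end{equation*}
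which is the projective bundle formula.\hfill$\square$\bigskip

\noindent Let $f:Y\to X$ be a birational morphism of smooth projective
$n$-folds, $D:=K_{Y/X}$, and let $f_m:J_m(Y)\to J_m(X)$ be the induced map of
$m$-jets. Denote by $C_e^m\subset J_m(Y)$ the locally closed set of jets having
order exactly $e$ along $D$. We use the lemma underlying the change of variables
formula (\cite[Lemma 3.4]{DL}; for arbitrary characteristic see \cite{SEBAG} and
\cite[Ch.~5, \S3]{CNS}):
\begin{equation}\label{COV}
\begin{array}{l}
\text{for $m\geq2e$ the set $C_e^m$ is a union of fibres of $f_m$, and}\\
\text{$C_e^m\to f_m(C_e^m)$ is a piecewise trivial $\mathbb{A}^e$-fibration.}
\end{array}
\end{equation}

\begin{proposition}\label{TRUNC}
Up to terms of degree $<4n^2$ we have
\begin{equation}\label{FORMULA}
\mathbb{L}^{2n^2}\,Q(X)=\sum_{e=0}^n\mathbb{L}^{-e}\,Q(C_e^{2n}).
\end{equation}
\end{proposition}

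\noindent\textit{Proof.} Both $J_{2n}(X)$ and $J_{2n}(Y)$ have dimension $r$, so
Lemma \ref{MEASURE} applies to all their locally closed subsets. The scheme
$J_{2n}(X)$ is a Zariski locally trivial $\mathbb{A}^{2n^2}$-bundle over $X$.
Hence the left-hand side of (\ref{FORMULA}) is $Q(J_{2n}(X))$. By (\ref{COV}) the
constructible sets $f_{2n}(C_e^{2n})$, $0\leq e\leq n$, are disjoint, and the
right-hand side is the value of $Q$ on their union. It remains to show that the
complement of this union has codimension $>n$, i.e., dimension $<2n^2$.

Suppose that the complement contains an irreducible locally closed set $A$ of
codimension $\leq n$. Let $\gamma$ be the generic arc of $X$ lying over $A$. Its
coefficients of order $>2n$, in \'etale coordinates, are algebraically
independent, so $\gamma$ is contained in no proper closed subset of $X$. By the
valuative criterion it lifts to an arc of $Y$, of some finite order $e$ along
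$D$. By the choice of $A$ we have $e>n$. The $2e$-jet of $\gamma$ is the generic
point of a subset of codimension $\leq n$ in $J_{2e}(X)$. But it lies in
$f_{2e}(C_e^{2e})$, which has codimension $\geq e$ by (\ref{COV}). This is a
contradiction.\hfill$\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{MAIN}: }Apply Theorem \ref{RES} to the
closure of the graph of the birational map in $X\times X'$. This is allowed,
because $2n\leq r+1$. We get a smooth projective $Y$ mapping birationally onto
both varieties, with $K_{Y/X}=K_{Y/X'}=:D$. The right-hand side of
(\ref{FORMULA}) depends only on $(Y,D)$. Hence
\begin{equation*}
\mathbb{L}^{2n^2}\big(Q(X)-Q(X')\big)
\end{equation*}
has degree $<4n^2$. All its terms have degree $\geq4n^2$, so it vanishes. The
three choices of $Q$ give (i), (ii) and (iii).\hfill$\square$

\begin{final}
(i) The size of $p$ enters only through (\ref{RECUR}), where it absorbs the
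term $N\delta/p$ of $\sigma_i$. We have not tried to optimize the constants. Can
the hypothesis on $p$ be removed from Theorem \ref{MAIN}?\smallskip\newline
(ii) The proof compares numerical invariants, and the isomorphism in (iii) is
not asserted to commute with Frobenius. Can it be chosen to do so?
\smallskip\newline
(iii) Over $\mathbb{C}$, K-equivalence also preserves the complex elliptic
genus. This genus is not additive, so the argument of the present section does
not reach it.
\end{final}

\section{Geometric applications}

\noindent In this section $k$ is again an arbitrary perfect field, all varieties
are projective of dimension $n$, and $p$ satisfies the bound of Theorem
\ref{MAIN}.\medskip

\noindent\textsf{(a) }\textbf{Pathologies in characteristic $p$. }Each of the
following properties can fail for a smooth projective variety. Theorem \ref{MAIN}
shows that such a failure can be neither created nor removed by a flop between
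smooth varieties.

\begin{corollary}
If one of two K-equivalent smooth varieties has any of the following properties,
then so does the other\emph{:}\smallskip\newline
\emph{(i)} \ \ the Hodge-de Rham spectral sequence degenerates at $E_1$\emph{;}
\smallskip\newline
\emph{(ii)} \ $h^{i,j}=h^{j,i}$ for all $i,j$\emph{;}\smallskip\newline
\emph{(iii)} the crystalline cohomology is torsion-free.
\end{corollary}

\noindent\textit{Proof.} Property (i) is equivalent to the equalities
$\dim H^s_{\mathrm{dR}}=\sum_{i+j=s}h^{i,j}$. So all three depend only on the
invariants of Theorem \ref{MAIN}.\hfill$\square$\bigskip

\noindent\textsf{(b) }\textbf{Crepant resolutions. }By \ref{EXS} (ii) we obtain:

\begin{corollary}
Let $Z$ be a normal $\mathbb{Q}$-Gorenstein variety admitting a projective
crepant desingularization $\widehat{Z}\to Z$. Then the numbers
\begin{equation*}
h^{i,j}_{\mathrm{str}}(Z):=h^{i,j}(\widehat{Z})
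\end{equation*}
and the isomorphism classes of the $W$-modules
$H^s_{\mathrm{crys}}(\widehat{Z}/W)$ do not depend on the choice of $\widehat{Z}$.
\end{corollary}

\noindent This defines string-theoretic Hodge numbers for such varieties in
large characteristic. No sign condition on $K_Z$ is needed, so singular Fano
varieties are covered along with Calabi-Yau varieties.

\begin{thebibliography}{99}\small

\bibitem{AQS} \textsc{Abramovich D., Quek M.H., Schober B.}: \textit{Torus
actions, weighted blow-ups, and desingularization of plane curves}, preprint,
2025.

\bibitem{ATW} \textsc{Abramovich D., Temkin M., W{\l}odarczyk J.}:
\textit{Functorial embedded resolution via weighted blowings up}, Algebra Number
Theory \textbf{18} (2024).

\bibitem{AP} \textsc{Annala T., Pstragowski P.}: \textit{A note on weight
filtrations at the characteristic}, preprint, 2025.

\bibitem{ASS} \textsc{Annala T., Satriano M., Sundbo E.}: \textit{Grothendieck
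ring of varieties and at-the-characteristic numerical invariants},
arXiv:2610.02690.

\bibitem{ARTIN} \textsc{Artin M.}: \textit{Algebraic approximation of structures
over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23-58.

\bibitem{BATYREV} \textsc{Batyrev V.V.}: \textit{Birational Calabi-Yau $n$-folds
have equal Betti numbers}, in: New Trends in Algebraic Geometry, Cambridge Univ.
Press, 1999, 1-11.

\bibitem{BERGH} \textsc{Bergh D.}: \textit{Functorial destackification of tame
stacks with abelian stabilisers}, Compositio Math. \textbf{153} (2017),
1257-1315.

\bibitem{CNS} \textsc{Chambert-Loir A., Nicaise J., Sebag J.}: \textit{Motivic
Integration}, Progress in Math. \textbf{325}, Birkh\"auser, 2018.

\bibitem{CP} \textsc{Cossart V., Piltant O.}: \textit{Resolution of singularities
of threefolds in positive characteristic} I, II, J. Algebra \textbf{320} (2008)
and \textbf{321} (2009).

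\bibitem{DL} \textsc{Denef J., Loeser F.}: \textit{Germs of arcs on singular
algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999),
201-232.

\bibitem{KEMPF} \textsc{Kempf G.R.}: \textit{Instability in invariant theory},
Ann. of Math. \textbf{108} (1978), 299-316.

\bibitem{MACLAGAN} \textsc{Maclagan D.}: \textit{Antichains of monomial ideals
are finite}, Proc. Amer. Math. Soc. \textbf{129} (2001), 1609-1615.

\bibitem{MCQ} \textsc{McQuillan M.}: \textit{Very functorial, very fast, and very
easy resolution of singularities}, Geom. Funct. Anal. \textbf{30} (2020),
858-909.

\bibitem{PS} \textsc{Perry A., Schreieder S.}: \textit{Resolution of
singularities in large characteristic}, in: Report on the first Jane Street
Math+AI Workshop, arXiv:2612.50916.

\bibitem{PP} \textsc{Pfister G., Popescu D.}: \textit{Die strenge
Approximationseigenschaft lokaler Ringe}, Invent. Math. \textbf{30} (1975),
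145-174.

\bibitem{QR} \textsc{Quek M.H., Rydh D.}: \textit{Weighted blow-ups}, preprint.

\bibitem{SEBAG} \textsc{Sebag J.}: \textit{Int\'egration motivique sur les
sch\'emas formels}, Bull. Soc. Math. France \textbf{132} (2004), 1-54.

\bibitem{WANG} \textsc{Wang C.-L.}: \textit{On the topology of birational minimal
models}, J. Differential Geom. \textbf{50} (1998), 129-146.

\bibitem{WLOD} \textsc{W{\l}odarczyk J.}: \textit{Functorial resolution by torus
actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
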